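\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theo}{Theorem}[section]
\newtheorem{defi}[theo]{Definition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathcal E}
\newcommand{\Var}{\operatorname{Var}}
\begin{document}

\begin{center}
{\LARGE\bf On the rigidity threshold for circle homeomorphisms\\[2mm] with several break points}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $f_1,f_2$ be piecewise $C^{2+\eta}$ circle homeomorphisms with irrational rotation number $\rho$, and let $h$ be a conjugacy which matches their break points and their jump ratios $\sigma_1,\dots,\sigma_d$. Put $\Theta=\sum|\log\sigma_i|$ and $\ell(\rho)=\liminf q\|q\rho\|$. We show that, up to absolute constants, $\ell(\rho)$ is the threshold for rigidity. If $\Theta<c\,\ell(\rho)$, then $h$ is a $C^{1+\gamma}$ diffeomorphism, whatever the number and the positions of the breaks. For every $\Theta>C\ell(\rho)$ there are continuum many piecewise analytic maps of this kind whose mutual conjugacies are singular. In particular rigidity fails for every irrational rotation number, including the golden mean. We also exhibit an elliptic periodic orbit of renormalization for maps with two breaks, so that renormalization is not hyperbolic.
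\end{abstract}

\section{Introduction}

We write $S^1=\mathbb R/\Z$ and denote by $\|x\|$ the distance from $x$ to $\Z$. All homeomorphisms preserve orientation. A circle homeomorphism $f$ is a \textbf{$P$-homeomorphism} if it is differentiable outside a countable set and $\log Df$ extends to a function of bounded variation. Denjoy's theorem holds in this class \cite[Ch.~VI]{He}. Hence any two $P$-homeomorphisms with the same irrational rotation number are conjugate, and one asks how regular the conjugacy is. It is called \textbf{singular} if its derivative vanishes almost everywhere.

We call $f$ piecewise $C^{2+\eta}$, $\eta>0$, if the circle is a finite union of closed arcs on each of which $f$ is a $C^{2+\eta}$ diffeomorphism. The \textbf{break points} of $f$ are the points $b$ at which the \textbf{jump ratio} $\sigma_f(b)=Df_-(b)/Df_+(b)$ differs from $1$. Put
\[
\kappa(f)=\sum_b\log\sigma_f(b),\qquad \Theta(f)=\sum_b|\log\sigma_f(b)|.
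\]

Different jumps tend to force a singular conjugacy. For one break this was shown by A.~Dzhalilov and K.~Khanin \cite{DK} and by A.~Dzhalilov, H.~Akin and S.~Temir \cite{DAT}. For two breaks, H.~Akhadkulov, A.~Dzhalilov and D.~Mayer \cite{ADM} obtained

\begin{theo}
Let $f_1,f_2$ be piecewise $C^{2+\eta}$, with two break points each and the same irrational rotation number. Suppose that the arcs between the break points have equal invariant measure and that $\kappa(f_1)\ne\kappa(f_2)$. Then the conjugacy is singular.
\end{theo}

This was extended to any number of breaks in \cite{DMS,Ad}. For rotation numbers of bounded type, A.~Adouani and H.~Marzougui \cite{AM} proved singularity whenever the products of the jump ratios along orbits cannot be matched.

What remains is the case of \textbf{break equivalent} maps, i.e.\ of a conjugacy $h$ with $\sigma_{f_2}(h(x))=\sigma_{f_1}(x)$ for all $x$. The rigidity problem asks whether such an $h$ is smooth. For one break of any size it is $C^1$ for all rotation numbers of bounded type and for almost all rotation numbers \cite{KhKm,KT,KKM}, though not for all \cite{KK}. For several breaks with $\kappa=0$ see \cite{CS,BT}. For $\kappa\ne0$ the renormalizations approach a space of piecewise M\"obius maps studied in \cite{GK,Te}, and the best result is due to N.~Goncharuk, I.~Gorbovickis and M.~Yampolsky \cite{GGY}. They say that the breaks are of \textbf{separated type} if they stay a definite distance apart in all renormalizations.

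\begin{theo}\label{GGY}
For rotation numbers of bounded type and sufficiently small $\Theta$, renormalization has a hyperbolic horseshoe. If moreover the breaks are of separated type, and $\Theta$ is small in terms of the separation, then break equivalent piecewise $C^{2+\eta}$ maps are $C^{1+\gamma}$ conjugate.
\end{theo}

These authors ask whether the separation hypothesis can be dropped, and they consider it likely that hyperbolicity persists for large breaks. We show that separation can be dropped. For large breaks we show that both hyperbolicity and rigidity fail, and we determine the order of magnitude of $\Theta$ at which rigidity is lost.

\begin{defi}\rm
A \textbf{non-rigid family} is a set of continuum many pairwise break equivalent, piecewise real-analytic $P$-homeomorphisms, whose break points lie on distinct orbits, with the following property. Every conjugacy between two different members which sends some break point into the orbit of a break point is singular.
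\end{defi}

In particular, no two members are $C^1$ conjugate. Put $\ell(\rho)=\liminf_{q\to\infty}q\|q\rho\|$. This number is positive exactly when $\rho$ is of bounded type. Our main result is

\begin{theo}\label{main}
There are absolute constants $c,C,d_0>0$ such that the following holds for every irrational $\rho$.
\begin{itemize}
\item[(1)] Let $f_1,f_2$ be piecewise $C^{2+\eta}$ with rotation number $\rho$, and let $h$ be a break equivalence between them. If $\Theta(f_1)<c\,\ell(\rho)$, then $h$ is a $C^{1+\gamma}$ diffeomorphism for some $\gamma>0$.
\item[(2)] For every $\Theta>C\ell(\rho)$ and every even $d\ge d_0$ there is a non-rigid family with rotation number $\rho$ and $d$ break points, whose jump ratios are all equal to $e^{\Theta/d}$ or all equal to $e^{-\Theta/d}$. If $\Theta>C$, both signs occur. The invariant measures of the arcs between the break points lie in $\mathbb Q+\mathbb Q\rho$.
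\end{itemize}
\end{theo}

Thus for every irrational $\rho$ and every $\sigma\neq1$ there is a non-rigid family with rotation number $\rho$ and all jump ratios equal to $\sigma$. When $\rho$ is of bounded type, the last sentence of (2) implies that the breaks are of separated type. So the failure of rigidity is not caused by degenerate combinatorics. Nor does it require many breaks:

\begin{theo}\label{sizes}
Let $\sigma_1,\dots,\sigma_d\neq1$ be positive numbers with $\kappa=\sum\log\sigma_i\ne0$. Suppose that at least two of the numbers $\log\sigma_i$ have the sign of $\kappa$. Then for every large integer $a$ there is a non-rigid family with these jump ratios, in which the arcs between the break points have rational invariant measure. Its rotation number is $[a,a,\dots]$ if $\kappa<0$, and $1-[a,a,\dots]$ if $\kappa>0$.
\end{theo}

\begin{theo}\label{elliptic}
For each $\sigma>0$, the renormalization of piecewise M\"obius maps with two breaks of jump ratio $\sigma$ has a periodic point $f_\sigma$, depending analytically on $\sigma$, with rotation number $(1+\sqrt5)/4=[1,4,4,\dots]$. The arc between its breaks has invariant measure $1/2$. Two of its multipliers have product $1$ and sum
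\[
34-\Big(\sqrt{17+4\sigma^{1/2}+4\sigma^{-1/2}}-1\Big)^2 .
\]
They lie on the unit circle when $4+2\sqrt2\le\sigma^{1/2}+\sigma^{-1/2}\le8$, for instance when $\sigma=49$.
\end{theo}

The operator in Theorem \ref{elliptic} is written out in Section 6. We do not optimize $c,C,d_0$, and we do not know whether two breaks suffice for non-rigidity with the golden mean.

The non-rigid families are obtained as local maxima of a free energy. At infinitely many scales this energy has two wells, and a well can be chosen independently at each of them. This is the mechanism of the Curie--Weiss model; see \cite{BKL} for a dynamical version. The functional was suggested by the relation between breaks and singular de Sitter tori \cite{MM}. Part (1) of Theorem \ref{main} is a contraction estimate for a discrepancy norm, and uses the summation by parts behind the Koksma--Hlawka inequality \cite{KN}. Instability of renormalization inside a topological class was found earlier, by other means, for Lorenz maps \cite{MW}.

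\section{Preliminaries and Notations}

Let $T(x)=x+\alpha$, where $\alpha$ is irrational with partial quotients $a_m$ and convergents $p_m/q_m$. Put $\Delta_m=q_m\alpha-p_m$ and $\Delta_{-1}=-1$. We use the following standard facts. First, $1/(2q_{m+1})<|\Delta_m|<1/q_{m+1}$. Second, the points $n\alpha$, $0\le n<q_m$, are at least $|\Delta_{m-1}|$ apart, and every point of $S^1$ is within $|\Delta_{m-1}|$ of one of them.

Write $S_n\psi=\sum_{k<n}\psi\circ T^k$. The \textbf{Denjoy--Koksma inequality} \cite[Ch.~VI]{He} states that
\begin{equation}\label{DK}
|S_q\psi|\le\Var\psi\qquad\text{if }\textstyle\int\psi\,dx=0,\ \gcd(p,q)=1,\ |\alpha-p/q|<q^{-2}.
\end{equation}
It also holds for rational $\alpha$.

\begin{defi}\rm
Let $\psi$ have bounded variation. A non-atomic probability measure $\nu$ on $S^1$ is \textbf{$\psi$-conformal} if $\nu(E+\alpha)=\int_Ee^\psi d\nu$ for all Borel sets $E$.
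\end{defi}

Such a measure has full support. Hence $H(x)=\nu([0,x])$ is a homeomorphism, and $f=HTH^{-1}$ is a $P$-homeomorphism with $\log Df\circ H=\psi$ at the continuity points of $\psi$. By Denjoy's theorem every $P$-homeomorphism with rotation number $\alpha$ arises in this way. Since $\int e^{S_n\psi}d\nu=1$ for all $n$, we have $\int\psi\,dx=0$.

\begin{lemm}\label{erg}
A $\psi$-conformal measure is ergodic, and it is determined by $\psi$.
\end{lemm}

\begin{proof}
We recall the classical argument. Let $E$ be invariant with $\nu(E)>0$, let $x$ be a density point of $E$, and let $J=[x-|\Delta_{m-1}|,x+|\Delta_{m-1}|]$. The arcs $T^nJ$, $0\le n<q_m$, cover the circle with multiplicity at most $3$. So $S_n\psi$ oscillates by at most $3\Var\psi$ on $J$, and
\[
\nu(S^1\setminus E)\le3e^{3\Var\psi}\,\nu(J\setminus E)/\nu(J)\longrightarrow0 .
\]
If $\nu,\nu'$ are both $\psi$-conformal, so is their average. The density of $\nu$ with respect to the average is invariant, hence constant.
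\end{proof}

\begin{lemm}\label{sing}
Let $\nu,\nu'$ be conformal, for possibly different functions. Let $\phi_j$ be uniformly bounded functions with $\sup|\phi_j\circ T-\phi_j|\to0$. If $\limsup\int\phi_jd\nu<\liminf\int\phi_jd\nu'$, then $\nu\perp\nu'$.
\end{lemm}

\begin{proof}
A weak$^*$ limit point of $\phi_j$ in $L^\infty(\nu+\nu')$ is $T$-invariant. By Lemma \ref{erg} it equals one constant $\nu$-a.e.\ and another constant $\nu'$-a.e. By assumption these constants differ.
\end{proof}

\section{The Energy and Discrepancy Tools}

Put $s(x)=\{x\}-\frac12$ for $x\notin\Z$, $s(0)=0$, and $G(x)=\frac12\{x\}(1-\{x\})$. Then $G'=-s$ and $G''=\delta_0-1$. Given real weights $\lambda_1,\dots,\lambda_d$ with sum $1$ and points $t_1,\dots,t_d\in S^1$, define for probability measures $\mu$ on $S^1$
\[
U(t)=\sum_i\lambda_iG(t-t_i),\qquad
\E(\mu)=\int U\,d\mu-\frac12\iint G(t-t')\,d\mu(t)\,d\mu(t').
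\]
Put also $M_\xi(\mu)=\int\|t-\xi\|\,d\mu(t)$. Since $U''=-1$ away from the $t_i$, every local maximum of $U$ is strict.

\begin{defi}\rm
A point $\xi$ is \textbf{stable} if it is a local maximum of $U$ and $U(t)-U(\xi)<G(t-\xi)$ for all $t\ne\xi$.
\end{defi}

\begin{lemm}\label{locmax}
If $\xi$ is stable and $r$ is small, then $\delta_\xi$ is the only maximizer of $\E$ on $\{M_\xi\le2r\}$.
\end{lemm}

\begin{proof}
We have $\E(\mu)-\E(\delta_\xi)=\iint k\,d\mu\,d\mu$, where $k(t,t')=\frac12(U(t)+U(t')-G(t-t'))-U(\xi)$. For a small open arc $J\ni\xi$ we have $k<0$ on $J\times J$ except at $(\xi,\xi)$. By stability there are $b>0$ and an open arc $J'\subset J$ about $\xi$ with $k\le-b$ on $J'\times J^c$. With $e=1-\mu(J')$ we get
\[
\E(\mu)-\E(\delta_\xi)\le\iint_{J\times J}k\,d\mu\,d\mu+2\mu(J^c)\big(e\max|k|-b(1-e)\big).
\]
If $M_\xi(\mu)$ is small, so is $e$. The right side is then negative unless $\mu=\delta_\xi$.
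\end{proof}

\begin{lemm}\label{wells}
For $\lambda=(\frac12,\frac12)$ and $t=(0,\frac12)$ there are two stable points. Whenever at least two weights are positive, there are distinct rational $t_i$ for which there are two stable points.
\end{lemm}

\begin{proof}
We start with two remarks.

(a) Let $\xi$ be a local maximum of $U$, and suppose that all the weight placed away from $\xi$ is positive and not zero. Then $U(t)-U(\xi)-G(t-\xi)$ is convex on $(\xi,\xi+1)$, is not constant, and vanishes at the endpoints. So $\xi$ is stable.

(b) Stable points persist when the $t_i$ are perturbed. Indeed, maximize the perturbed $U$ over a fixed small arc about $\xi$. At the new maximum the required inequality is trivial on this arc, and it holds outside by uniform convergence.

By (b) we may allow the $t_i$ to coincide or to be irrational. Let $\lambda_1,\lambda_2>0$. Suppose that one of them, say $\lambda_1$, is less than $1$. Put $t_1=0$ and all other $t_i=\frac12$. Then $U$ has local maxima at $\lambda_1/2$ and $1-\lambda_1/2$, and they are stable by (a). This includes the first assertion.

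If $\lambda_1,\lambda_2\ge1$, put $t_1=u$, $t_2=-u$ and all other $t_i=0$, with $u>0$ small. Then $U'(0+)=\frac12-\lambda_1+O(u)<0$ and $U'(0-)=\lambda_2-\frac12+O(u)>0$, so $0$ is stable by (a). For $u=0$ we have $U=G$, for which $\frac12$ is stable. By (b) there is a second stable point near $\frac12$.
\end{proof}

Let $n$ be a prime, $\Z_n=\frac1n\Z/\Z$, and let $\alpha'$ be a non-zero element of $\Z_n$. As $s$ is odd, there is a function $W$ on $\Z_n$ with
\begin{equation}\label{W}
W(x+\alpha')-W(x)=s(x).
\end{equation}

\begin{lemm}\label{Wlemma}
Let $\gcd(p,q)=1$, $\Delta=q\alpha'-p<0$ and $L=1/(q|\Delta|)\ge2$. Then for $x\in\Z_n$ and integers $|k|\le2L$,
\[
W(x+k\Delta)-W(x)=L\big(G(q(x+k\Delta))-G(qx)\big)+O(1),
\]
with an absolute constant.
\end{lemm}

\begin{proof}
We may assume $k>0$. We have $W(x+\Delta)-W(x)=\sum_{i<q}s(x+ip/q+i\Delta/q)$, while $\sum_{i<q}s(x+ip/q)=s(qx)$. If $\|qx\|>1/L$, no point $x+ip/q$ is within $|\Delta|$ of $\Z$, and the two sums differ by at most $q|\Delta|=1/L$. Otherwise they differ by at most $3$. Along the points $x+i\Delta$, $0\le i<k$, the second case occurs at most $9$ times. Hence
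\[
W(x+k\Delta)-W(x)=\sum_{i<k}s(qx-i/L)+O(1)=L\int_{qx-k/L}^{qx}s(t)\,dt+O(1).\qedhere
\]
\end{proof}

We turn to the tools for rigidity. Assume $\ell(\alpha)>0$ and put $\ell=\ell(\alpha)/2$, $A=1/\ell$. Fix $m_0$ with $q_m|\Delta_m|\ge\ell$ for $m\ge m_0$. For these $m$ we have $a_{m+1}\le q_{m+1}/q_m\le A$. From now on $C$ denotes absolute constants. Constants denoted by $C'$ may depend on the data of the problem.

The \textbf{rectangle} $P(x,t,N)$ consists of the arcs $[x,x+t)+n\alpha$, $0\le n<N$. For a signed measure $\tau$ we write $\tau(x,t,N)$ for the sum of the measures of these arcs. For $tN\le\ell$ put
\[
I(t,N)=\{m\ge0:\ q_{m+1}>N/100,\ |\Delta_{m-1}|>t/100\}.
\]
Let $j(t)$ be the first index with $|\Delta_j|\le t/100$. Since $q_{j+1}>50/t>N$, the set $I(t,N)$ is an interval of integers with largest element $j(t)$.

\begin{lemm}\label{cover}
Let $tN\le\ell$ and $I=I(t,N)$.
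\begin{itemize}
\item[i)] For all $x,y\in S^1$ we can write $y=x+\sum_{m\in I}b_m\Delta_m+k\alpha+u$, with integers $0\le b_m\le a_{m+1}$ and $0\le k\le N/100$, and with $|u|\le t/100$.
\item[ii)] $\sum_{m\in I,\,m\ge m_0}a_{m+1}\le CA\big(1+\log\frac{\ell}{tN}\big)$.
\end{itemize}
\end{lemm}

\begin{proof}
i) Let $j=j(t)$. Choose $0\le n<q_{j+1}$ with $\|y-x-n\alpha\|\le|\Delta_j|$, and expand greedily $n=\sum_{m\le j}b_mq_m$. Let $k$ be the sum of the terms with $m<i=\min I$. Then $k=0$ if $i=0$, and $k<q_i\le N/100$ otherwise.

ii) Suppose that $q_u,\dots,q_v$ lie in an interval $[Y,AY]$, with $u\ge m_0$. From $a_{m+1}q_m=q_{m+1}-q_{m-1}$ we get $\sum_{u\le m<v}a_{m+1}\le2q_v/q_u\le2A$. Also $a_{v+1}\le A$. The $q_m$ in question lie between $N/(100A)$ and $100/t$. This range is covered by $3+\log_A(10^4\ell/(tN))$ such intervals, and $A>2$.
\end{proof}

A rectangle is \textbf{small} if $t\le t_0$ and $tN\le\ell$. Here $t_0=t_0(\alpha)$ is chosen so that, for small rectangles, the $N$ arcs are disjoint, $j(t)\ge m_0$, and $I(t,N)\subset[m_0,\infty)$ whenever $tN>\ell/2$.

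\section{Proofs of Theorems \ref{main} and \ref{sizes}}

We first state three lemmas, which are proved in Section 5. For the first one, fix non-zero weights $\lambda_i$ with sum $1$ and distinct points $t_i$ for which there are two stable points $\xi^0,\xi^1$. Fix $r>0$ as in Lemma \ref{locmax} for both points, so small that
\begin{equation}\label{r}
2r<\|\xi^0-\xi^1\|,\qquad 2r<\|t_i-t_l\|\quad(i\ne l).
\end{equation}
In this lemma and its applications, $p_j/q_j$ denotes a sequence of fractions in lowest terms with $q_j\to\infty$, and $\Delta_j=q_j\alpha-p_j$.

\begin{lemm}\label{measures}
There is $K\ge2$, depending only on the $\lambda_i$, $t_i$ and $r$, with the following property. Let $\kappa>0$, let $\alpha$ be irrational and $\beta_1,\dots,\beta_d\in S^1$. Suppose that
\begin{equation}\label{hyp}
\Delta_j<0,\qquad L_j:=\frac1{q_j|\Delta_j|}>K\Big(1+\frac1\kappa\Big),\qquad q_j\beta_i\to t_i\ \text{ in }S^1.
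\end{equation}
After passing to a subsequence, there is for every $\omega\in\{0,1\}^{\mathbb N}$ a measure $\nu=\nu_\omega$ which is conformal for
\begin{equation}\label{psi}
\psi(x)=\kappa\sum_i\lambda_is(x-\beta_i)-\frac\kappa2\big((s*\nu)(x)+(s*\nu)(x+\alpha)\big)
\end{equation}
and satisfies $\int\|q_jx-\xi^{\omega_j}\|\,d\nu\le r$ for all $j$.
\end{lemm}

In the other two lemmas $\ell(\alpha)>0$, and $\psi$ is a function with zero mean and $\Var\psi\le c_0\ell$. Here $c_0$ is a small absolute constant.

\begin{lemm}\label{apriori}
If $\nu$ is $\psi$-conformal, then $\nu(J)\le C'|J|^{2/3}$ for all arcs $J$. After decreasing $t_0(\alpha)$, we have $\nu(x,t,N)\le C(\ell tN)^{1/2}$ for all small rectangles.
\end{lemm}

For $0<\gamma\le\frac16$ and a cut-off $0<t_*<1$ put
\[
w(t,N)=(\ell tN)^{1/2}\max(t,t_*)^\gamma,\qquad
X(\tau)=\sup_{\text{small rectangles}}\frac{|\tau(x,t,N)|}{w(t,N)}.
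\]

\begin{lemm}\label{discr}
Let $\tau$ be a non-atomic signed measure with $\tau(S^1)=0$ and $X(\tau)<\infty$. Define $\tau_m$ by
\[
\tau(E+\Delta_m)=\int_Ee^{S_{q_m}\psi}d\tau+\tau_m(E).
\]
Suppose that $|\tau_m|(x,t,N)\le B\,w(t,N)$ for all small rectangles and all $m$ with $|\Delta_{m-1}|\le200A^2t$. Then $X(\tau)\le C'|\tau|(S^1)+CAB$, where $C'$ depends only on $\alpha$.
\end{lemm}

Lemma \ref{measures} has the following consequence.

\begin{prop}\label{family}
Under the hypotheses \eqref{hyp} there is a non-rigid family with rotation number $\alpha$ and jump ratios $e^{\kappa\lambda_i}$. In the linearizing coordinate its break points are the $\beta_i$.
\end{prop}

\begin{proof}
Let $H_\omega(x)=\nu_\omega([0,x])$ and $f_\omega=H_\omega TH_\omega^{-1}$. We have $(s*\nu_\omega)(x)=x-H_\omega(x)+\mathrm{const}$. So by \eqref{psi} the lift of $f=f_\omega$ satisfies
\[
\log Df(y)=\tfrac\kappa2\,(y+f(y))+c(y),
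\]
where $c$ is a step function with jumps $-\kappa\lambda_i$ at the points $H_\omega(\beta_i)$. Between these points $e^{-\kappa f(y)/2}+e^{c(y)}e^{\kappa y/2}$ is constant. Thus $f_\omega$ is piecewise analytic, and in fact piecewise M\"obius in the coordinate $e^{\kappa y/2}$. Its jump ratios are $e^{\kappa\lambda_i}$, and $H_{\omega'}H_\omega^{-1}$ is a break equivalence. The $\beta_i$ lie on distinct orbits, since $q_j(\beta_i-\beta_l)\to t_i-t_l\neq0$ while $q_j\alpha\to0$.

Choose continuum many sequences $\omega$ which vanish at all even $j$, and any two of which differ at infinitely many $j$. Let $\omega\ne\omega'$ be two of them. A conjugacy from $f_\omega$ to $f_{\omega'}$ has the form $y\mapsto H_{\omega'}(H_\omega^{-1}(y)-z)$. It is singular if $\nu_\omega\perp\nu'$, where $\nu'(E)=\nu_{\omega'}(E-z)$. If it sends a break point into the orbit of a break point, then $z\in\beta_i-\beta_l+\Z\alpha$, so $q_jz\to t_i-t_l$.

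The functions $\phi_j(x)=\|q_jx-\xi^{\omega_j}\|$ satisfy $|\phi_j\circ T-\phi_j|\le|\Delta_j|$ and
\[
\int\phi_j\,d\nu_\omega\le r,\qquad\int\phi_j\,d\nu'\ge\|\xi^{\omega'_j}-\xi^{\omega_j}+q_jz\|-r.
\]
If $i=l$, restrict to the $j$ with $\omega_j\ne\omega'_j$. If $i\ne l$, restrict to even $j$. In both cases \eqref{r} and Lemma \ref{sing} give $\nu_\omega\perp\nu'$.
\end{proof}

Conjugation by $x\mapsto-x$ changes the sign of the rotation number and inverts all jump ratios. We use this below to reduce to $\kappa>0$.

\medskip
\noindent\textbf{Proof of Theorem \ref{sizes}.} Assume $\kappa>0$ and put $\lambda_i=\kappa^{-1}\log\sigma_i$. Take rational $t_i$ from Lemma \ref{wells}, with common denominator $n$, and put $\beta_i=t_i$. The denominators $q_m$ of $[a,a,\dots]$ are purely periodic modulo $n$. So $q_m\equiv1\pmod n$ for infinitely many even $m$. For $\alpha=1-[a,a,\dots]$ these denominators give fractions with $\Delta<0$, $L>a$ and $q\beta_i=t_i$. Proposition \ref{family} applies once $a\ge K(1+1/\kappa)$. \qed

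\medskip
\noindent\textbf{Proof of Theorem \ref{main}(2).} Let $K$ correspond to $\lambda=(\frac12,\frac12)$, $t=(0,\frac12)$. Take $C=2K$ and $d_0=4K$. Write $d=2m$, $\kappa=\Theta/m$ and $\ell'=\min(1,\Theta/C)$, so that $\ell'>\ell(\rho)$. There are infinitely many coprime pairs $(P,Q)$ with $Q|Q\rho-P|<\ell'$ and a fixed sign of $Q\rho-P$. If $\Theta>C$, either sign can be prescribed. After a reflection we may assume $Q\rho-P<0$.

Put $m_1=\gcd(Q,m)$ and $m_2=m/m_1$. Since $Q/m_1$ is prime to $m_2$, there is $0\le k<m_2$ with $kQ/m_1\equiv P\pmod{m_2}$. Along a subsequence $m_1$ and $k$ are constant. Define
\[
\alpha=\frac{m_1\rho-k}{m_2},\qquad q=\frac Q{m_1},\qquad p=\frac{P-kq}{m_2}.
\]
Then $p$ and $q$ are coprime, and $\Delta=q\alpha-p=(Q\rho-P)/m_2<0$. Moreover
\[
\frac1{q|\Delta|}>\frac m{\ell'}=\max\Big(m,\frac{2K}\kappa\Big)\ge K\Big(1+\frac1\kappa\Big).
\]
Put $\beta_1=0$. If $q$ is odd infinitely often, put $\beta_2=\frac12$. Otherwise $p$ is eventually odd, and we put $\beta_2=\alpha/2$. In both cases $q\beta_2\to\frac12$ along a subsequence. Proposition \ref{family} gives a non-rigid family $f_\omega$ with rotation number $\alpha$ and two breaks of jump ratio $e^{\kappa/2}=e^{\Theta/d}$.

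Take the lifts of $f_\omega$ with translation number $\alpha$, and put
\[
F_\omega(y)=\big(f_\omega^{m_2}(m_1y)+k\big)/m_1 .
\]
This defines a circle homeomorphism with rotation number $\rho$. In the linearizing coordinate its break points are $(\beta_i-n\alpha+l)/m_1$, where $i=1,2$, $0\le n<m_2$ and $0\le l<m_1$. These $d$ points belong to $\mathbb Q+\mathbb Q\rho$ and lie on distinct orbits. Each has jump ratio $e^{\Theta/d}$. Every conjugacy between $F_\omega$ and $F_{\omega'}$ is a rescaled lift of a conjugacy between $f_\omega$ and $f_{\omega'}$. If the former sends a break point into the orbit of a break point, so does the latter. Hence the $F_\omega$ form a non-rigid family. \qed

\medskip
\noindent\textbf{Proof of Theorem \ref{main}(1).} Put $\alpha=\rho$ and $\kappa=\kappa(f_1)=\kappa(f_2)$.

\emph{Step 1: reduction to small variation.} Let $f$ be $f_1$ or $f_2$. The function $D^2f/Df$ has integral $\kappa$. The functions $D(v\circ f-v)$, $v\in C^\infty(S^1)$, are dense among the $L^1$ functions with zero mean. Indeed, if $\chi\in L^\infty$ annihilates them, then $\chi\circ f^{-1}-\chi$ is constant. This constant is $0$ because $\chi$ is bounded, so $\chi$ is constant by Lemma \ref{erg}.

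Conjugating $f$ by a diffeomorphism with derivative proportional to $e^v$ adds $v\circ f-v$ to $\log Df$. We can therefore make $\Var\log Df$ smaller than any number exceeding $\Theta+|\kappa|$. For small $c$ we may thus assume $\Var\log Df_i\le c_0\ell$.

Write $f_i=H_iTH_i^{-1}$ with $H_2=h\circ H_1$. Let $\nu_i$ be the corresponding $\psi_i$-conformal measures, and put $n_i=(D^2f_i/Df_i)\circ H_1$ for $i=1$ and $n_i=(D^2f_i/Df_i)\circ H_2$ for $i=2$. The jumps of $\psi_1$ and $\psi_2$ agree. So $\phi=\psi_2-\psi_1$ is continuous, has zero mean, and has derivative
\begin{equation}\label{dphi}
d\phi=\kappa(\nu_2-\nu_1)+(n_2-\kappa)\nu_2-(n_1-\kappa)\nu_1 .
\end{equation}
By Lemma \ref{apriori} the $n_i$ are piecewise H\"older. Choose $\gamma\le\frac16$ not exceeding their exponent, and so small that $(200A^2)^\gamma\le2$. The three measures in \eqref{dphi} have total mass $0$, and their norms $X$ are finite by Lemma \ref{apriori}. In what follows $C'$ does not depend on $t_*$.

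\emph{Step 2: the last two terms.} Apply Lemma \ref{discr} to $\psi_i$ and $\tau=(n_i-\kappa)\nu_i$. Here
\[
\tau_m=\big(n_i(\cdot+\Delta_m)-n_i\big)e^{S_{q_m}\psi_i}\nu_i .
\]
The bracket is at most $C'|\Delta_m|^\gamma$ outside a fixed number of arcs of length $|\Delta_m|$, and it is bounded on these arcs. If $|\Delta_{m-1}|\le200A^2t$, then \eqref{DK} and Lemma \ref{apriori} give
\[
|\tau_m|(x,t,N)\le C't^\gamma(\ell tN)^{1/2}+C't^{2/3}\le C'w(t,N).
\]
Hence $X((n_i-\kappa)\nu_i)\le C'$. Writing $X=X(\nu_2-\nu_1)$, we get $X(d\phi)\le|\kappa|X+C'$.

\emph{Step 3: Birkhoff sums of $\phi$.} Any two points differ by $n\alpha+u$ with $0\le n<q_m$ and $|u|\le|\Delta_{m-1}|$. We have
\[
S_{q_m}\phi(x+n\alpha)-S_{q_m}\phi(x)=S_n\phi(x+\Delta_m)-S_n\phi(x).
\]
So the oscillation of $S_{q_m}\phi$ is bounded by the $d\phi$-measures of two rectangles with $t\le|\Delta_{m-1}|$ and $N\le q_m$. If $|\Delta_{m-1}|\le t_0$, each of them splits into $\lceil A\rceil$ narrower small rectangles, with $w\le\ell\max(|\Delta_{m-1}|,t_*)^\gamma$. For the finitely many other $m$ we use \eqref{DK}. As $S_{q_m}\phi$ has zero mean, we obtain for all $m$
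\begin{equation}\label{birk}
\sup|S_{q_m}\phi|\le(4|\kappa|X+C')\max(|\Delta_{m-1}|,t_*)^\gamma .
\end{equation}

\emph{Step 4: contraction.} Apply Lemma \ref{discr} to $\psi_1$ and $\tau=\nu_2-\nu_1$. Now $\tau_m=(e^{S_{q_m}\psi_2}-e^{S_{q_m}\psi_1})\nu_2$. By \eqref{DK}, \eqref{birk} and Lemma \ref{apriori} we may take $B=C|\kappa|X+C'$. Therefore $X\le C'+CA|\kappa|X$. Since $A|\kappa|\le2c$, for small $c$ this yields $X\le C'$. Letting $t_*\to0$ in \eqref{birk} gives
\[
\sup|S_{q_m}\phi|\le C'|\Delta_{m-1}|^\gamma .
\]

The partial quotients are bounded, so all Birkhoff sums of $\phi$ are uniformly bounded. By the Gottschalk--Hedlund theorem, $\phi=g\circ T-g$ with $g$ continuous. Normalize $g$ by $\int e^gd\nu_1=1$. Then $e^g\nu_1$ is $\psi_2$-conformal, so it equals $\nu_2$ by Lemma \ref{erg}. Thus $h$ is a $C^1$ diffeomorphism with $Dh=e^{g}\circ H_1^{-1}$.

It remains to see that $Dh$ is H\"older. A small number $u$ is a sum of terms $b_m\Delta_m$ with $|b_m|\le a_{m+1}$ and $|\Delta_m|\le|u|$. Hence $|g(x+u)-g(x)|\le C'|u|^\gamma$. Further, an arc of length $|\Delta_{m-1}|$ is covered by boundedly many consecutive $\Delta_m$-translates of any subarc of length $|\Delta_m|$. By \eqref{DK} and induction, arcs of length $|\Delta_m|$ have $\nu_1$-measure at least $(C')^{-m-1}$. So $H_1^{-1}$ is H\"older. \qed

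\section{Proofs of Lemmas \ref{measures} -- \ref{discr}}

\begin{proof}[Proof of Lemma \ref{measures}]
Put $\Lambda=(\max\E-\min\E+1)/r$. By Lemma \ref{locmax} and compactness there is $g>0$ such that, for $\xi=\xi^0,\xi^1$,
\begin{equation}\label{gap}
\E(\mu)-\Lambda(M_\xi(\mu)-r)\le\E(\delta_\xi)-4g\qquad\text{whenever }M_\xi(\mu)\ge r .
\end{equation}
Choose $0<\varepsilon<r$ with $\varepsilon\sum|\lambda_i|\le g$, and so small that $\E(\mu)\ge\E(\delta_\xi)-g$ for every $\mu$ supported within $\varepsilon$ of $\xi$. We require $K\ge1/\varepsilon$. Pass to a subsequence along which
\begin{equation}\label{sparse}
\|q_j\beta_i-t_i\|<\varepsilon,\qquad q_j|\Delta_l|>2^j\quad\text{for }l<j .
\end{equation}

\emph{Step 1: a finite problem.} Fix $\omega$ and $J$. Choose a prime $n$ and $\alpha',\beta_i'\in\Z_n$ within $1/J$ of $\alpha,\beta_i$. We take them so close that the strict inequalities in \eqref{hyp} and \eqref{sparse} remain true for $j\le J$ with $\alpha',\beta_i'$ in place of $\alpha,\beta_i$. In Steps 1 and 2, the numbers $\Delta_j,L_j$ refer to $\alpha'$.

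Let $W$ be as in \eqref{W}. For a probability measure $\nu$ on $\Z_n$ put $S(\nu)=-\sum\nu(x)\log\nu(x)$ and $M_j(\nu)=\int\|q_jx-\xi^{\omega_j}\|\,d\nu$. Define the free energy and its penalized version by
\begin{align*}
\Phi(\nu)&=S(\nu)+\kappa\sum_i\lambda_i\int W(x-\beta_i')\,d\nu(x)-\frac\kappa2\iint W(x-y)\,d\nu(x)\,d\nu(y),\\
\Psi(\nu)&=\Phi(\nu)-\kappa\Lambda\sum_{j\le J}L_j\max(M_j(\nu)-r,0).
\end{align*}
Let $\nu$ be a maximizer of $\Psi$.

\emph{Step 2: $M_j(\nu)<r$ for all $j\le J$.} Suppose that $M_j(\nu)\ge r$, and write $\xi=\xi^{\omega_j}$, $L=L_j$. For $x\in\Z_n$ consider the integers $|k|\le L$ for which $q_j(x+k\Delta_j)=q_jx-k/L$ is within $\varepsilon$ of $\xi$. There are at least $\varepsilon L$ of them. Move $x$ to $x+k\Delta_j$, with $k$ chosen uniformly among them. Let $\Pi(x,x')$ be this Markov kernel, and let $\tilde\nu=\nu\Pi$. We compare the terms of $\Psi(\tilde\nu)$ and $\Psi(\nu)$.

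First, $\sum_x\Pi(x,x')\le(2L+1)/(\varepsilon L)\le3/\varepsilon$. By Jensen's inequality,
\[
S(\nu)-S(\tilde\nu)=\sum_{x,x'}\nu(x)\Pi(x,x')\log\frac{\tilde\nu(x')}{\nu(x)}\le\log\frac3\varepsilon .
\]

Next let $\mu,\tilde\mu$ be the images of $\nu,\tilde\nu$ under $x\mapsto q_jx$. Apply Lemma \ref{Wlemma} to both terms containing $W$; in the double integral $x$ and $y$ move independently. Replacing $q_j\beta'_i$ by $t_i$ costs at most $\kappa Lg$. So these terms increase by at least
\[
\kappa L\big(\E(\tilde\mu)-\E(\mu)-g\big)-C\kappa\textstyle\sum|\lambda_i| .
\]
Moreover $\E(\tilde\mu)\ge\E(\delta_\xi)-g$, and the $j$-th penalty vanishes for $\tilde\nu$.

Finally consider the other penalties. For $l<j$ the point $q_lx$ moves by at most $q_lL|\Delta_j|=q_l/q_j$. For $l>j$ we use $q_l\Delta_j\equiv q_j\Delta_l\pmod1$ to see that it moves by at most $|\Delta_l|/|\Delta_j|$. By \eqref{sparse},
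\[
\sum_{l\ne j}L_l\,|M_l(\tilde\nu)-M_l(\nu)|\le\sum_{l<j}\frac1{q_j|\Delta_l|}+\sum_{l>j}\frac1{q_l|\Delta_j|}\le1 .
\]

Together with \eqref{gap}, these estimates give
\[
\Psi(\tilde\nu)-\Psi(\nu)\ge2g\kappa L-\log\frac3\varepsilon-\kappa\Big(\Lambda+C\sum|\lambda_i|\Big).
\]
For a suitable $K$ the right side is positive when $L>K(1+1/\kappa)$. This contradicts maximality.

\emph{Step 3: the Euler--Lagrange equation.} By Step 2, $\nu$ is a local maximum of $\Phi$. The entropy has infinite slope at the boundary of the simplex, so all masses $\nu(x)$ are positive. Hence
\[
\log\nu(x)=\kappa\sum_i\lambda_iW(x-\beta_i')-\frac\kappa2\int\big(W(x-y)+W(y-x)\big)\,d\nu(y)+\mathrm{const}.
\]
Subtract this identity at $x$ from the one at $x+\alpha'$, and use \eqref{W} and the oddness of $s$. Writing now $\nu_J$ and $\alpha_J$ for $\nu$ and $\alpha'$, we get
\begin{equation}\label{EL}
\nu_J(x+\alpha_J)=e^{\psi_J(x)}\nu_J(x).
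\end{equation}
Here $\psi_J$ is given on all of $S^1$ by \eqref{psi}, with $\nu_J,\alpha_J,\beta_i'$ in place of $\nu,\alpha,\beta_i$. It has zero mean and variation at most $V=2\kappa(1+\sum|\lambda_i|)$.

\emph{Step 4: the limit.} Let $\nu$ be a weak limit of $\nu_J$ along a subsequence. Then $M_j(\nu)\le r$ for all $j$. By \eqref{EL} and \eqref{DK}, we have $\nu_J(E+q_j\alpha_J)\ge e^{-V}\nu_J(E)$ for $j\le J$ and all sets $E$. Applying this to small arcs about a point $x$ gives $\nu(\{x+q_j\alpha\})\ge e^{-V}\nu(\{x\})$ for all $j$. Hence $\nu$ has no atoms.

It follows that $s*\nu_J\to s*\nu$ uniformly. The $\psi_J$ are uniformly bounded, and they converge to $\psi$ uniformly on compact sets avoiding the $\beta_i$. Testing \eqref{EL} against continuous functions, we conclude that $\nu$ is $\psi$-conformal.
\end{proof}

\begin{proof}[Proof of Lemma \ref{apriori}]
Let $tN\le\ell$, $I=I(t,N)$ and $V=\Var\psi$. The mean of $\nu(y-t-N\alpha,3t,2N)$ over $y\in S^1$ is $6tN$. Choose $y$ for which it is at most $6tN$. By Lemma \ref{cover} i), a translate of $P(x,t,N)$ by $\sum_{m\in I} b_m\Delta_m$ lies in this larger rectangle. By \eqref{DK} and Lemma \ref{cover} ii), for small $c_0$,
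\[
\nu(x,t,N)\le6tN\exp\Big(V\sum_{m\in I}a_{m+1}\Big)\le C_1\,\ell\,(tN/\ell)^{2/3}.
\]
The constant $C_1$ depends only on $\alpha$, and taking $N=1$ gives the first assertion. If $I\subset[m_0,\infty)$, then $C_1$ is absolute, and the second assertion follows. Otherwise $N\le100q_{m_0}$, so $C_1(tN/\ell)^{1/6}\le1$ once $t_0$ is small.
\end{proof}

\begin{proof}[Proof of Lemma \ref{discr}]
Write $V=\Var\psi$ and $X=X(\tau)$, and take $\psi$ right continuous. Fix the size $(t,N)$ of a small rectangle and put $w=w(t,N)$. If $t>t_0/2$, then $|\tau(x,t,N)|\le C'|\tau|(S^1)\,w$. So assume $t\le t_0/2$. We first estimate the effect of three kinds of translations.

(a) If $|u|\le t/100$, then $|\tau(x+u,t,N)-\tau(x,t,N)|\le Xw/5$. Indeed, the two rectangles differ by two rectangles of size $(|u|,N)$.

(b) If $0\le k\le N/100$, then $|\tau(x+k\alpha,t,N)-\tau(x,t,N)|\le Xw/5$. Here they differ by two rectangles of size $(t,k)$.

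(c) If $m\in I(t,N)$ and $|\Delta_{m-1}|\le200A^2t$, then
\[
|\tau(x+\Delta_m,t,N)-\tau(x,t,N)|\le(CVX+B)\,w .
\]

To prove (c) we must bound the $\tau$-integral of $e^F-1$ over $P(x,t,N)$, where $F(z,n)=S_{q_m}\psi(z+n\alpha)$ for $z\in[x,x+t)$ and $0\le n<N$. By \eqref{DK}, $|F|\le V$. The variation of $F$ in $z$ is at most $101V$, because $|\Delta_{m-1}|>t/100$. Next,
\[
F(z,n+1)-F(z,n)=\psi(z+n\alpha+\Delta_m)-\psi(z+n\alpha).
\]
As $N<100q_{m+1}$, the variation of $F$ in $n$ is at most $101V$. As the arcs of the rectangle are disjoint, the variations in $z$ of these differences add up to at most $2V$.

Summation by parts in both variables now represents $F$ as a superposition of indicator functions of rectangles $P(x,t',N')$, $t'\le t$, $N'\le N$, with total absolute weight at most $205V$. This family of indicators is closed under products. So $e^F-1$ is such a superposition with total weight at most $e^{205V}-1\le CV$. Each indicator has $\tau$-integral at most $Xw$ in absolute value. This proves (c).

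\emph{Case 1: $tN\le\ell/2$.} The rectangle $P(x,2t,N)$ is small, and
\[
\tau(x,t,N)=\tfrac12\tau(x,2t,N)+\tfrac12\big(\tau(x,t,N)-\tau(x+t,t,N)\big).
\]
The first term is at most $2^{-1/3}Xw$ in absolute value. Let $j=j(t)$ and write $t=b|\Delta_j|+u$ with $b$ an integer and $0\le u<|\Delta_j|\le t/100$. We have $|\Delta_{j-1}|<1/q_j\le A|\Delta_j|$. Hence $|\Delta_{j-1}|\le At$ and $b\le100A$. Using (c) $b$ times and (a) once, we get
\[
|\tau(x,t,N)|\le\big(2^{-1/3}+\tfrac1{10}\big)Xw+CA(VX+B)w .
\]

\emph{Case 2: $tN>\ell/2$.} The continuous function $y\mapsto\tau(y,t,N)$ has zero mean, so it vanishes at some $y$. Join $x$ to $y$ as in Lemma \ref{cover} i). Every $m\in I(t,N)$ satisfies $m\ge m_0$, and hence $|\Delta_{m-1}|<1/q_m<100A/N<200A^2t$. By Lemma \ref{cover} ii) we need (c) at most $CA$ times, and we need (a) and (b) once each. Thus
\[
|\tau(x,t,N)|\le\tfrac25Xw+CA(VX+B)w .
\]

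Since $2^{-1/3}+\frac1{10}<\frac9{10}$ and $AV\le c_0$, we have shown that
\[
X\le C'|\tau|(S^1)+\big(\tfrac9{10}+Cc_0\big)X+CAB .
\]
For small $c_0$ the lemma follows, because $X<\infty$.
\end{proof}

\section{Proof of Theorem \ref{elliptic}}

We describe renormalization by first return maps to two segments, one around each break, in the spirit of \cite{Te}. This presentation and the usual one by a single segment are obtained from each other by passing to first return maps, so the choice does not affect the multipliers.

Let $I_z$, $z\in\Z/2$, be two copies of the projective segment $[0,\infty]$. A map of \textbf{type} $(u,v)\in(\Z/2)^2$, with positive parameters $y_z,A_z,B_z$, has the M\"obius branches
\begin{align*}
U_z&:[0,1]\subset I_z\to[y_{z+u},\infty]\subset I_{z+u},&U_z(x)&=y_{z+u}\Big(1+\frac{B_zx}{1-x}\Big),\\
V_z&:[1,\infty]\subset I_z\to[0,y_{z+v}]\subset I_{z+v},&V_z(x)&=\frac{y_{z+v}(x-1)}{x-1+A_z}.
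\end{align*}
Every M\"obius exchange with this combinatorics has exactly one such form, up to M\"obius changes of coordinates on the segments. For type $(1,0)$, gluing $\infty\in I_z$ to $0\in I_{z+1}$ gives a circle homeomorphism. Its breaks lie on the orbits of the two points $1\in I_z$. The total jump ratio on such an orbit is
\begin{equation}\label{sigma}
\sigma_z=\frac{D(V_{z+u}U_z)(1)}{D(U_{z+v}V_z)(1)}=\frac{A_zA_{z+u}}{B_zB_{z+v}\,y_{z+u}\,y_{z+v}} .
\end{equation}
The maps with $\sigma_0=\sigma_1=\sigma$ form a manifold of dimension four, as in \cite{GK}.

If $y_0,y_1>1$, the step $\mathsf R$ is the first return to the segments $[0,y_z]$, rescaled by $\varphi_z(x)=(y_z-1)x/(y_z-x)$. The new branches are $V_z'=\varphi_{z+v}V_z\varphi_z^{-1}$ and $U_z'=\varphi_{z+u+v}V_{z+u}U_z\varphi_z^{-1}$, and the new type is $(u+v,v)$. Reading off $V'_z(\infty)$, the pole of $V'_z$ and the zero of $U'_z$, we find
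\[
\mathsf R:\quad y_z'=\frac{(y_z-1)(y_{z+v}-1)}{A_{z+v}},\quad A_z'=y_z,\quad B_z'=\frac{B_z}{(1-y_z^{-1})(1-y_{z+u}^{-1})}.
\]
If $y_0,y_1<1$, the step $\mathsf L$ is the first return to the segments $[y_z,\infty]$. It leads to type $(u,u+v)$, and the symmetry $x\mapsto1/x$ gives
\[
\mathsf L:\quad y_z'=\frac{B_{z+u}}{(y_z^{-1}-1)(y_{z+u}^{-1}-1)},\quad B_z'=\frac1{y_z},\quad A_z'=\frac{A_z}{(1-y_z)(1-y_{z+v})}.
\]
Up to signs these are the flip formulas for shear coordinates \cite{FG}. Both steps preserve \eqref{sigma}. Starting from type $(1,0)$, the steps $\mathsf R,\mathsf L,\mathsf R,\mathsf L,\mathsf R,\mathsf L$ are applied to the types
\[
(1,0),\ (1,0),\ (1,1),\ (0,1),\ (0,1),\ (1,1),
\]
and they return to type $(1,0)$. Let $\mathcal R$ be their composition.

Define $p,\tilde p>0$ by $p(1+p)=\sigma^{1/2}$ and $\tilde p(1+\tilde p)=\sigma^{-1/2}$. Put $Y=1+1/\tilde p$ and $Z=p/(1+p)$, so that
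\[
\frac{(Y-1)^2}Y=\frac Z{(1-Z)^2}=\sigma^{1/2}.
\]
Let $f_\sigma$ be the map of type $(1,0)$ with $y_z=Y$, $A_z=Y/(1-Z)^2$ and $B_z=1/Z$ for both $z$. By \eqref{sigma} its jump ratios equal $\sigma$. The step $\mathsf R$ gives $y'_z=Z$, and the step $\mathsf L$ then restores all the parameters. So $\mathcal Rf_\sigma=f_\sigma$.

The map $f_\sigma$ commutes with the exchange of the two segments. Hence the arc between the breaks has invariant measure $\frac12$. The quotient by this exchange has the alternating itinerary of the linear map given by $x+g$ on $[-1,0]$ and $x-1$ on $[0,g]$, where $g=(1+\sqrt5)/2$. So the rotation number of $f_\sigma$ is $-1/(2+2g)\equiv g/2\pmod1$.

By the same symmetry, $D\mathcal R$ preserves the space of variations of $(\log y_z,\log A_z,\log B_z)$ of the form $(-1)^z(\eta,a,b)$. Put $e_u=(-1)^u$ and $e_v=(-1)^v$. Along the orbit of $f_\sigma$ the linearized steps are
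\begin{align*}
\mathsf R&:\ \eta'=(1+e_v)(1+\tilde p)\eta-e_va,&a'&=\eta,&b'&=b-(1+e_u)\tilde p\,\eta,\\
\mathsf L&:\ \eta'=(1+e_u)(1+p)\eta+e_ub,&a'&=a+(1+e_v)p\,\eta,&b'&=-\eta .
\end{align*}
In type $(1,0)$, such a variation preserves the $\sigma_z$ exactly when $b=0$. The first three steps send $(\eta,a,0)$ to $(\bar\eta,0,-\bar a)$, where
\[
\begin{pmatrix}\bar\eta\\ \bar a\end{pmatrix}=M(p,\tilde p)\begin{pmatrix}\eta\\ a\end{pmatrix},\qquad
M(p,\tilde p)=\begin{pmatrix}1+4p(1+\tilde p)&-2p\\ 2(1+\tilde p)&-1\end{pmatrix}.
\]
The last three steps send $(\bar\eta,0,-\bar a)$ to $(\eta'',a'',0)$, where $(\eta'',a'')$ is the image of $(\bar\eta,\bar a)$ under $M(\tilde p,p)$. Both matrices have determinant $-1$.

Put $S=\sigma^{1/2}+\sigma^{-1/2}$. Since $p(1+p)\,\tilde p(1+\tilde p)=1$ and $(2p+1)(2\tilde p+1)=\sqrt{17+4S}$, we get
\[
\operatorname{tr}\big(M(\tilde p,p)M(p,\tilde p)\big)=18+4(p+\tilde p+2p\tilde p)-4S=34-\big(\sqrt{17+4S}-1\big)^2 .
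\]
At $\sigma=1$ the trace is $18=g^6+g^{-6}$, the hyperbolic value of the linear model. It lies in $[-2,2]$ exactly when $4+2\sqrt2\le S\le8$. \qed

\end{document}
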